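\documentclass[a4paper, 12pt, oneside]{amsart}

\usepackage[a4paper, textwidth=155mm, textheight=220mm, hcentering]{geometry}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\set{\lbrace}{\rbrace}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\supp}{\operatorname{supp}}

\title[Dense Orbits of Polynomial Maps]{Dense Orbits of Complex Polynomial Maps:\\ From Nowhere Bulging to Chaos on $\CC^n$}
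\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\geq 3$ there is a polynomial self-map of $\CC^n$ with a dense orbit.
The maps are explicit cubics with integer coefficients; in dimension three one can take
$F(z,x,y)=(z^2-2z+x,\,-4xyz,\,(x+y)^2z)$.
The iterated images of any nonempty open set eventually cover any compact set, so the Fatou set is empty and there is no basin at infinity.
Moreover, the repelling periodic points are dense and the measure of maximal entropy has full support.
Escaping orbits are brought back by the cancellation that causes nowhere bulging in attracting skew products.
The case $n=2$ remains open.
\end{abstract}
\maketitle

\section{Introduction}

A polynomial map of $\CC^n$ is a map
\begin{equation*}
    F=(F_1,\dots,F_n)\colon \CC^n\to\CC^n
\end{equation*}
whose components are complex polynomials in $n$ variables.
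We are interested in a basic question about its iterates: \emph{can such a map have an orbit that is dense in $\CC^n$?}
Density always refers to the Euclidean topology.

Holomorphy alone is no obstruction.
Latt\`es maps have dense orbits on the Riemann sphere (see \cite{Milnor}), the exponential map has dense orbits in $\CC$ by a theorem of Misiurewicz \cite{Misiurewicz}, and a generic volume preserving holomorphic automorphism of $\CC^n$, $n\geq2$, has dense orbits by work of Forn{\ae}ss and Sibony \cite{FS} (see also \cite{AL}).
What stands in the way for polynomials is the basin at infinity.
In one variable, a polynomial of degree at least two sends a whole neighborhood of infinity to infinity, and an affine map has no dense orbit either.

The obstruction persists in the classes of polynomial maps that are usually studied in higher dimensions.
There is an open set of escaping points for regular polynomial endomorphisms \cite{BJ}, for H\'enon maps \cite{FM}, and, by the work of Favre and Jonsson \cite{FJ}, for every dominant polynomial map of $\CC^2$ whose topological degree is smaller than its first dynamical degree.
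A skew product over a polynomial in one variable has no dense orbit because its base has none.

The question also arises in functional analysis, where maps with a dense orbit are called hypercyclic.
Bernardes \cite{Bernardes} showed that a homogeneous polynomial of degree at least two on a Banach space is never hypercyclic.
In contrast, Mart\'inez-Gim\'enez and Peris \cite{MP} found nonlinear hypercyclic polynomials on every separable complex Banach space of infinite dimension, and Bernardes and Peris \cite{BP} found mixing polynomials of every positive degree on every separable Fr\'echet space of infinite dimension.
These results leave out the spaces $\CC^n$.
The closest statement for $\CC^n$ that we know of is the observation, recorded by Cardeccia and Muro \cite[Section 2]{CM}, that the homogeneous lift of a Latt\`es map has an orbit whose scalar multiples are dense.
To our knowledge, no complex polynomial map with a dense orbit was known in any finite dimension.

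We will obtain the strongest of the following three properties.

\begin{definition}\label{def:exact}
    A continuous map $F\colon\CC^n\to\CC^n$ is
    \begin{enumerate}
        \item \emph{hypercyclic} if it has a dense forward orbit,
        \item \emph{mixing} if for all nonempty open sets $U,V$ we have $F^j(U)\cap V\neq\emptyset$ for all large $j$, and
        \item \emph{exact} if for every nonempty open set $U$ and every compact set $K$ we have $K\subset F^j(U)$ for all large $j$.
    \end{enumerate}
\end{definition}

Our first result answers the question.

\begin{theorem}\label{thm:main}
    For every $n\geq3$ there is an exact polynomial map $F\colon\CC^n\to\CC^n$ of degree three with integer coefficients.
    For $n=3$, one can take
    \begin{equation}\label{eq:example}
        F(z,x,y)=\bigl(z^2-2z+x,\ -4xyz,\ (x+y)^2z\bigr).
    \end{equation}
    In particular, $F$ is mixing, the points with dense forward orbit form a dense $G_\delta$ set, the iterated preimages of every point are dense, and the Fatou set of $F$ is empty.
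\end{theorem}

Here the Fatou set may be taken with respect to any metrizable compactification of $\CC^n$.
This includes the one-point compactification, for which locally uniform escape to infinity counts as normal behavior.

The second result describes the periodic points and the statistics of the same maps.
The terms used in it are recalled in Section~\ref{sec:preliminaries}.

\begin{theorem}\label{thm:measure}
    The maps constructed for Theorem~\ref{thm:main} have dominant topological degree $5\cdot2^{n-2}$, and their equilibrium measure $\mu$ gives positive mass to every nonempty open subset of $\CC^n$.
    The repelling periodic points are dense in $\CC^n$, and $\mu$-almost every orbit visits every nonempty open set with positive lower frequency.
\end{theorem}

Thus these maps are also chaotic in the sense of Devaney and frequently hypercyclic.
We do not settle the case $n=2$.
Our maps are not injective, and we also leave open whether a polynomial automorphism can have a dense orbit.

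The idea that removes the basin at infinity comes from Potthink's study \cite{Potthink} of skew products $(z,w)\mapsto(f(z)+r(z,w),g(w))$ near an attracting invariant fiber $\set{w=0}$ on which $r$ vanishes.
Following earlier examples of Potthink and Raissy \cite{PR}, it is shown in \cite[Theorem 1.2]{Potthink} that the basin at infinity of the polynomial $f$ is \emph{nowhere bulging}, that is, contained in the Julia set of the skew product, whenever $\deg f$ lies strictly between the multiplicity of $g$ at $0$ and the degree of $r$ in $z$.
The reason is a competition of growth rates.
Along an escaping orbit, an arbitrarily small perturbation eventually becomes as large as the main term.
For a suitable initial value of $w$ the two cancel, and the orbit lands on $\set{z=0}$.

In that setting, $w$ tends to $0$ whatever $z$ does, so no orbit is dense.
We use the same cancellation for maps of the form
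\begin{equation}\label{eq:form}
    F(z,w)=\bigl(f(z)+\ell(w),\ zH(w)\bigr),\qquad f(z)=z^2-2z,
\end{equation}
where $w\in\CC^{n-1}$, $\ell$ is a linear form, and $H$ is the homogeneous lift of a Latt\`es map.
This adds two features.
First, the factor $z$ allows a large first coordinate to pull $w$ away from $0$, so the invariant line $\set{w=0}$ no longer traps nearby orbits.
Second, the direction of $w$ moves chaotically, and by passing close to $\set{\ell=0}$ it weakens the perturbation by any prescribed amount.
This provides a second free parameter, which we need because both $\abs{z}$ and $\norm{w}$ have to be controlled.
We do not use the results of \cite{Potthink} themselves.
In place of the forward estimates made there, we follow backward orbits, along which the comparison of growth rates becomes a contraction of $\RR^2$.

\subsection*{Outline of the paper}
Section~\ref{sec:preliminaries} collects the known results that we use.
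In Section~\ref{sec:main}, we construct the maps and reduce Theorem~\ref{thm:main} to two lemmata on backward invariant sets.
Section~\ref{sec:backward} contains the estimate for backward orbits on which both lemmata rest, and they are proved in Sections~\ref{sec:bulging} and~\ref{sec:hyperplane}.
Theorem~\ref{thm:measure} is proved in Section~\ref{sec:measure}.

\subsection*{Notation}
Points of the complex projective space $\PP^k$ are regarded as lines in $\CC^{k+1}$, and $[w]$ is the line through $w\neq0$.
A \emph{backward orbit} of $x_0$ under a map $g$ is a sequence $(x_j)_{j\geq0}$ with $g(x_j)=x_{j-1}$ for $j\geq1$.
We write $\log^+x=\max\set{0,\log x}$, $\Log$ for the principal logarithm, and $\norm{\cdot}_\infty$ for the maximum norm.
The symbol $O(1)$ stands for a number or vector bounded by a constant that depends only on the map $F$ and on choices made once and for all, such as norms and charts.

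\section{Preliminaries}\label{sec:preliminaries}

A holomorphic map with finite fibers between complex manifolds of the same dimension is open (see \cite[Section 15.1]{Rudin}).
If $g$ is such a map and $y_i\to g(x)$, then for large $i$ there are points $x_i\to x$ with $g(x_i)=y_i$.

A fixed point of a holomorphic map $g$ is \emph{repelling} if all eigenvalues of the derivative have modulus greater than one.
In a chart centered at such a point, there are a norm and a constant $\theta<1$ for which the local inverse $\psi$ of $g$ satisfies
\begin{equation}\label{eq:repelling}
    \norm{\psi(\tau)}\leq\theta\norm{\tau}
\end{equation}
for all small $\tau$.
In particular, the point has arbitrarily small open neighborhoods $W$ with $W\subset g(W)$.

From one-dimensional dynamics we need the following.

\begin{theorem}[{\cite[\S14 and \S16]{Milnor}}]\label{thm:milnor}
    Let $R$ be a rational function of degree at least two whose critical points are all preperiodic but not periodic.
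    Then the Julia set of $R$ is $\PP^1$, and every nonempty open set $V\subset\PP^1$ satisfies $R^j(V)=\PP^1$ for all large $j$.
\end{theorem}

The polynomial $f(z)=z^2-2z=(z-1)^2-1$ is conjugate to a Chebyshev polynomial.
The function $\chi(u)\coloneqq1+u+u^{-1}$ maps $\set{\abs{u}>1}$ biholomorphically onto $\CC\setminus[-1,3]$, and for $\abs{u}>1$,
\begin{equation}\label{eq:chebyshev}
    f(\chi(u))=\chi(u^2),\qquad \chi(u)\neq0,\qquad \log^+\abs{\chi(u)}=\log\abs{u}+O(1).
\end{equation}

The rest of this section is needed only for Theorem~\ref{thm:measure}.
For a dominant rational self-map $F$ of $\PP^n$ and $0\leq p\leq n$, the \emph{dynamical degree} $d_p(F)$ is the exponential growth rate of the action of $(F^j)^*$ on $H^{p,p}(\PP^n)$.
We have $d_0(F)=1$ and $d_1(F)\leq\deg F$, and $d_n(F)$ is the \emph{topological degree}, the number of preimages of a generic point.
A holomorphic endomorphism of degree two has $d_p=2^p$.
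The topological degree is called \emph{dominant} if $d_n(F)>d_p(F)$ for all $p<n$.

\begin{theorem}[Dinh--Nguy\^en, {\cite[Theorem 1.1]{DN}}]\label{thm:DN}
    Let $F\colon\PP^n\dashrightarrow\PP^n$, $h\colon\PP^k\dashrightarrow\PP^k$, and $\pi\colon\PP^n\dashrightarrow\PP^k$ be dominant rational maps with $\pi\circ F=h\circ\pi$.
    Then the relative dynamical degrees $\delta_0,\dots,\delta_{n-k}$ of $F$ satisfy, for $0\leq p\leq n$,
    \begin{equation*}
        d_p(F)=\max\set{d_j(h)\,\delta_{p-j}\mid 0\leq j\leq k,\ 0\leq p-j\leq n-k}.
    \end{equation*}
\end{theorem}

\begin{theorem}[Guedj \cite{Guedj}, Dinh--Sibony \cite{DS}, Dinh--Nguy\^en--Truong \cite{DNT}]\label{thm:DNT}
    Let $F$ be a rational self-map of $\PP^n$ with dominant topological degree $d$.
    Then there is a probability measure $\mu$, the \emph{equilibrium measure}, which has no mass on proper analytic subsets and satisfies $F^*\mu=d\cdot\mu$ and $F_*\mu=\mu$.
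    It is mixing, and it is the unique measure of maximal entropy.
    If $P_j$ is the set of repelling fixed points of $F^j$, then $d^{-j}$ times the counting measure of $P_j$ converges weakly to $\mu$.
\end{theorem}

The last assertion is \cite[Theorem 1.1]{DNT}.

\section{Proof of \texorpdfstring{Theorem~\ref{thm:main}}{the main theorem}}\label{sec:main}

Let $k\geq1$ and $n=k+2$, and write the points of $\CC^n$ as $(z,w)$ with $z\in\CC$ and $w\in\CC^{k+1}$.
Let $H\colon\CC^{k+1}\to\CC^{k+1}$ be a homogeneous quadratic map with $H^{-1}(0)=\set{0}$.
It induces a holomorphic map $h\colon\PP^k\to\PP^k$.
Both $H$ and $h$ are surjective with finite fibers, and a generic point has $2^{k+1}$ preimages under $H$.

\begin{definition}\label{def:admissible}
    Let $\ell$ be a linear form on $\CC^{k+1}$.
    The pair $(H,\ell)$ is \emph{admissible} if
    \begin{enumerate}[label=(\alph*)]
        \item\label{adm:a} every nonempty open set $V\subset\PP^k$ satisfies $h^j(V)=\PP^k$ for all large $j$,
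        \item\label{adm:b} $h$ has a repelling fixed point $t_*$ in the hyperplane $\set{\ell=0}$, and
        \item\label{adm:c} every point of $\PP^k$ has a preimage under $h$ outside this hyperplane.
    \end{enumerate}
\end{definition}

We will show that the map \eqref{eq:form} is exact for every admissible pair.
Such pairs are provided by symmetric products of a Latt\`es map, a construction due to Ueda \cite{Ueda}.

\begin{lemma}\label{lemma:existence}
    For every $k\geq1$ there is an admissible pair with integer coefficients.
    For $k=1$, one can take $H(x,y)=(-4xy,(x+y)^2)$ and $\ell(x,y)=x$.
\end{lemma}

\begin{proof}
    In the coordinate $\tau=x/y$, the map $(x,y)\mapsto(-4xy,(x+y)^2)$ induces
    \begin{equation*}
        R(\tau)=\frac{-4\tau}{(1+\tau)^2}.
    \end{equation*}
    The critical points of $R$ are $\pm1$, and $1\mapsto-1\mapsto\infty\mapsto0\mapsto0$.
    Hence Theorem~\ref{thm:milnor} applies to $R$.

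    Identify $\CC^{k+1}$ with the space of polynomials of degree at most $k$ in a variable $T$.
    Each of them can be written as $w=\prod_{i=1}^k(x_i+y_iT)$, and we set
    \begin{equation*}
        H(w)\coloneqq\prod_{i=1}^k\bigl(-4x_iy_i+(x_i+y_i)^2T\bigr),\qquad \ell(w)\coloneqq w(0)=x_1\cdots x_k.
    \end{equation*}
    Each coefficient of $H(w)$ is $(y_1\cdots y_k)^2$ times a symmetric integer polynomial in the quotients $\tau_i=x_i/y_i$ which has degree at most two in each variable.
    Such a polynomial is an integer polynomial of total degree at most two in the elementary symmetric functions of the $\tau_i$.
    Therefore the coefficients of $H(w)$ are integer quadratic forms in the coefficients of $w$.
    A factor of $H(w)$ vanishes only if $x_i=y_i=0$, so $H^{-1}(0)=\set{0}$.

    Multiplication of linear factors defines a continuous surjection $\Theta\colon(\PP^1)^k\to\PP^k$ with $h\circ\Theta=\Theta\circ(R\times\dots\times R)$.
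    Since the preimage under $\Theta$ of a nonempty open set contains a product of nonempty open sets, \ref{adm:a} follows from Theorem~\ref{thm:milnor}.
    Every point of $\PP^1$ has a preimage under $R$ other than $0$, which gives \ref{adm:c}.

    The point $t_*\coloneqq[T^k]$ is fixed by $h$ and lies in $\set{\ell=0}$.
    Put $s_j\coloneqq\sum_i\tau_i^j$.
    Then $s_1,\dots,s_k$ are local coordinates centered at $t_*$.
    For $m>k$, the function $s_m$ is a weighted homogeneous polynomial of weight $m$ in these coordinates, so it has no linear part.
    Since $R(\tau)=-4\tau+O(\tau^2)$, there are constants $c_{j,m}$ with
    \begin{equation*}
        s_j\circ h=\sum_iR(\tau_i)^j=(-4)^js_j+\sum_{m>j}c_{j,m}s_m
    \end{equation*}
    near $t_*$.
    Thus the derivative of $h$ at $t_*$ is triangular with eigenvalues $(-4)^j$, $1\leq j\leq k$, and \ref{adm:b} holds.
\end{proof}

For the rest of the paper, $(H,\ell)$ is an admissible pair and $F$ is given by \eqref{eq:form}.
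Set
\begin{equation*}
    \Omega\coloneqq\set{(z,w)\in\CC^n\mid w\neq0},\qquad \pi\colon\Omega\to\PP^k,\quad\pi(z,w)\coloneqq[w].
\end{equation*}
Then
\begin{equation}\label{eq:omega}
    F^{-1}(\Omega)=\Omega\cap\set{z\neq0},
\end{equation}
and $\pi\circ F=h\circ\pi$ on this set.
Let $v_*$ be the nonzero vector on the line $t_*$ with $H(v_*)=v_*$.
The plane $\Pi\coloneqq\set{(z,yv_*)\mid z,y\in\CC}$ is invariant, with
\begin{equation}\label{eq:plane}
    F(z,yv_*)=(f(z),\,zy^2v_*).
\end{equation}
It contains the fixed point $q\coloneqq(3,v_*/3)$.
The derivative of $F$ at $q$ has the eigenvalues $4$ and $2$ along $\Pi$, and it acts on the normal space as the derivative of $h$ at $t_*$.
Hence $q$ is repelling.

The next two lemmata describe the preimages under $F$ away from and close to the hyperplane $\set{z=0}$.

\begin{lemma}\label{lemma:preimages}
    The preimages of $(z',w')\in\CC^n$ in $\set{z\neq0}$ are the points $(\zeta^2,v/\zeta)$, where $H(v)=w'$ and $\zeta$ is a nonzero solution of
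    \begin{equation}\label{eq:quintic}
        \zeta^5-2\zeta^3-z'\zeta+\ell(v)=0.
    \end{equation}
    In particular, the restriction of $F$ to $\set{z\neq0}$ is an open map.
\end{lemma}

\begin{proof}
    Every point of $\set{z\neq0}$ has the form $(\zeta^2,v/\zeta)$ with $\zeta\neq0$, and its image is $(\zeta^4-2\zeta^2+\ell(v)/\zeta,\,H(v))$.
    This proves the first assertion.
    The restriction therefore has finite fibers, so it is open.
\end{proof}

\begin{lemma}\label{lemma:lifting}
    Let $w\in\CC^{k+1}$ satisfy $\ell(w)\neq0$, and let $(z_i',w_i')\to(\ell(w),0)$.
    Assume that each $w_i'$ lies on a line $t_i'\in\PP^k$, and that $t_i'\to h([w])$.
    Then for large $i$ there are points $p_i$ with $F(p_i)=(z_i',w_i')$ and $p_i\to(0,w)$.
\end{lemma}

\begin{proof}
    As $h$ is open, there are vectors $w_i\to w$ with $h([w_i])=t_i'$.
    Then $w_i'=\e_iH(w_i)$ for complex numbers $\e_i$, and $\e_i\to0$ because $H(w)\neq0$.
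    The functions
    \begin{equation*}
        \lambda\mapsto f(\e_i/\lambda^2)+\lambda\ell(w_i)-z_i'
    \end{equation*}
    converge locally uniformly on $\CC\setminus\set{0}$ to $\lambda\mapsto(\lambda-1)\ell(w)$.
    By Hurwitz's Theorem, they have zeros $\lambda_i\to1$.
    Take $p_i\coloneqq(\e_i/\lambda_i^2,\lambda_iw_i)$.
\end{proof}

\begin{definition}
    A set $A\subset\CC^n$ is \emph{saturated} if it is closed and $F^{-1}(A)\cap\set{z\neq0}\subset A$.
\end{definition}

By \eqref{eq:omega}, if $A$ is saturated, then every backward orbit of a point of $A\cap\Omega$ stays in $A\cap\Omega$.
The main work lies in the following two lemmata, which are proved in Sections~\ref{sec:bulging} and~\ref{sec:hyperplane}.

\begin{lemma}\label{lemma:A}
    A saturated set that meets $\Omega$ contains the hyperplane $\set{z=0}$.
\end{lemma}

\begin{lemma}\label{lemma:B}
    The only saturated set that contains $\set{z=0}$ is $\CC^n$.
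\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    For the pairs of Lemma~\ref{lemma:existence}, the map $F$ is cubic with integer coefficients, and it equals \eqref{eq:example} when $k=1$.
    We show that $F$ is exact.
    Let $U\subset\CC^n$ be open and nonempty.

    Let $P\coloneqq\bigcup_{m\geq0}F^{-m}(q)$.
    Since $F$ is open on $\set{z\neq0}$, the closure of $P$ is saturated.
    It contains $q\in\Omega$, so $P$ is dense by Lemmata~\ref{lemma:A} and~\ref{lemma:B}.
    Choose $p\in U$ and $m\geq0$ with $F^m(p)=q$.
    By \eqref{eq:omega}, the orbit of $p$ avoids $\set{z=0}$, and thus $F^m(U)$ is a neighborhood of $q$.
    As $q$ is repelling, $F^m(U)$ contains an open neighborhood $W$ of $q$ with $W\subset F(W)$.

    The sets $W_j\coloneqq F^j(W)\subset F^{m+j}(U)$ increase with $j$.
    Let $G$ be the union of their interiors.
    Every compact subset of $G$ lies in $W_j$ for all large $j$, so it suffices to prove that $G=\CC^n$.
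    By openness,
    \begin{equation}\label{eq:G}
        F(G\cap\set{z\neq0})\subset G.
    \end{equation}
    Hence $\CC^n\setminus G$ is saturated.
    It does not contain $q$, so by Lemmata~\ref{lemma:A} and~\ref{lemma:B} it does not meet $\Omega$.
    In other words, $\Omega\subset G$.

    Suppose that $(z',0)\notin G$ for some $z'\neq0$.
    Then there are points $(z_j',w_j')\notin W_j$ that converge to $(z',0)$.
    Choose lines $t_j'\in\PP^k$ containing $w_j'$, and pass to a subsequence along which $t_j'\to t'$.
    By \ref{adm:c}, there is a vector $w$ with $h([w])=t'$ and $\ell(w)=z'$.
    Lemma~\ref{lemma:lifting} gives preimages $p_j$ of $(z_j',w_j')$ that converge to $(0,w)\in\Omega\subset G$.
    Thus there is an index $j_0$ with $p_j\in W_{j_0}$ for all large $j$ in the subsequence.
    For large such $j$ we obtain $(z_j',w_j')\in W_{j_0+1}\subset W_j$, a contradiction.
    So $G$ contains every point other than the origin.
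    Since $F(2,0)=(0,0)$, it contains the origin as well by \eqref{eq:G}.
    Therefore $F$ is exact.

    Taking a single point for the compact set in Definition~\ref{def:exact}, we see that $F$ is mixing and that the iterated preimages of every point are dense.
    If $(V_i)$ is a countable basis of nonempty open sets, then the points with dense forward orbit form the set $\bigcap_i\bigcup_jF^{-j}(V_i)$, which is a dense $G_\delta$ set by Baire's Theorem.
    Finally, if the iterates were normal near some point as maps into a metrizable compactification, they would be equicontinuous there.
    This is impossible, since the images of every open set eventually contain two prescribed distinct points.
\end{proof}

\section{Backward Orbits}\label{sec:backward}

In this section, we show that the sizes of $z$ and $w$ along suitable backward orbits follow a piecewise linear model up to a bounded error.
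The model is read off from the Newton polygon of \eqref{eq:quintic}.

Fix a norm on $\CC^{k+1}$ with $\abs{\ell(w)}\leq\norm{w}$ for all $w$.
For $(z,w)\in\Omega$, define
\begin{equation*}
    L(z,w)\coloneqq(\log^+\abs{z},\,\log\norm{w})\in\RR^2,\qquad
    \beta([w])\coloneqq\log\frac{\norm{w}}{\abs{\ell(w)}}\in[0,\infty].
\end{equation*}
The map $L$ is continuous, and preimages of compact sets under $L$ are compact subsets of $\Omega$.
The number $\beta(t)$ measures how much the perturbation $\ell$ is weakened in the direction $t$.
For $b\in[0,\infty]$, define $\Phi_b\colon\RR^2\to\RR^2$ by
\begin{equation}\label{eq:model}
    \Phi_b(\sigma,\rho)\coloneqq\Bigl(\hat\sigma,\ \frac{\rho-\hat\sigma}{2}\Bigr),
    \qquad\text{where}\quad
    \hat\sigma\coloneqq\max\set*{0,\ \frac{\sigma}{2},\ \frac{\rho-2b}{5}}.
\end{equation}
The second entry of the maximum corresponds to a step in which the perturbation is negligible, and the third to a step in which $f(z)$ and $\ell(w)$ cancel.

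\begin{lemma}\label{lemma:shadowing}
    There is a constant $C>0$ with the following property.
    Let $p_0\in\Omega$, let $(t_j)_{j\geq0}$ be a backward orbit of $t_0=\pi(p_0)$ under $h$, and let $\xi_0\in\RR^2$.
    Define $\xi_j\coloneqq\Phi_{\beta(t_j)}(\xi_{j-1})$ for $j\geq1$.
    Then $p_0$ has a backward orbit $(p_j)_{j\geq0}$ in $\Omega$ such that, for all $j$,
    \begin{equation*}
        \pi(p_j)=t_j\qquad\text{and}\qquad\norm{L(p_j)-\xi_j}_\infty\leq C+\norm{L(p_0)-\xi_0}_\infty.
    \end{equation*}
\end{lemma}

\begin{proof}
    We first treat a single step.
    Let $p'=(z',w')\in\Omega$ with $L(p')=(\sigma,\rho)$, and let $t\in h^{-1}([w'])$.
    Choose $v$ on the line $t$ with $H(v)=w'$.
    Since $H$ is homogeneous and vanishes only at $0$, we have $\log\norm{v}=\rho/2+O(1)$.
    Moreover, $\abs{\ell(v)}=e^{-\beta(t)}\norm{v}$.

    Let $\zeta$ be a solution of \eqref{eq:quintic} of largest modulus, and put
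    \begin{equation*}
        M\coloneqq\max\set{1,\ \abs{z'}^{1/4},\ \abs{\ell(v)}^{1/5}}.
    \end{equation*}
    Vieta's formulas give $2\leq10\abs{\zeta}^2$, $\abs{z'}\leq5\abs{\zeta}^4$, and $\abs{\ell(v)}\leq\abs{\zeta}^5$.
    Hence $M\leq3\abs{\zeta}$, and in particular $\zeta\neq0$.
    If $\abs{\zeta}>2M$, then
    \begin{equation*}
        \abs{\zeta}^5\leq2\abs{\zeta}^3+\abs{z'}\abs{\zeta}+\abs{\ell(v)}\leq\Bigl(\frac12+\frac1{16}+\frac1{32}\Bigr)\abs{\zeta}^5,
    \end{equation*}
    which is false.
    So $M/3\leq\abs{\zeta}\leq2M$.
    With $\hat\sigma$ as in \eqref{eq:model} for $b=\beta(t)$, this yields
    \begin{equation*}
        \log\abs{\zeta^2}=2\log M+O(1)=\hat\sigma+O(1),\qquad
        \log\norm{v/\zeta}=\frac{\rho-\hat\sigma}{2}+O(1).
    \end{equation*}
    As $\hat\sigma\geq0$, the first estimate also holds for $\log^+\abs{\zeta^2}$.
    By Lemma~\ref{lemma:preimages}, the point $p\coloneqq(\zeta^2,v/\zeta)\in\Omega$ therefore satisfies
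    \begin{equation}\label{eq:onestep}
        F(p)=p',\qquad\pi(p)=t,\qquad\norm{L(p)-\Phi_{\beta(t)}(L(p'))}_\infty\leq C_0,
    \end{equation}
    with a constant $C_0$ that is independent of $p'$ and $t$.

    Next, $\hat\sigma$ is a $\frac12$-Lipschitz function of $(\sigma,\rho)$ for the maximum norm.
    Consequently, every map $\Phi_b$ is $\frac34$-Lipschitz.
    Choose the points $p_j$ successively by \eqref{eq:onestep}.
    The errors $E_j\coloneqq\norm{L(p_j)-\xi_j}_\infty$ satisfy $E_j\leq C_0+\frac34E_{j-1}$, and induction gives $E_j\leq4C_0+E_0$.
\end{proof}

As long as the perturbation is negligible, the model is the linear map
\begin{equation}\label{eq:Lambda}
    \Lambda(\sigma,\rho)\coloneqq\Bigl(\frac\sigma2,\ \frac\rho2-\frac\sigma4\Bigr),
    \qquad\text{with}\quad
    \Lambda^j(\sigma,\rho)=2^{-j}\Bigl(\sigma,\ \rho-\frac{j\sigma}2\Bigr)\quad\text{for }j\in\ZZ.
\end{equation}

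\begin{lemma}\label{lemma:linear}
    For $0\leq a<\infty$, let $S_a\coloneqq\set{(\sigma,\rho)\mid\sigma\geq0,\ \rho\leq2\sigma+2a}$.
    Then $\Lambda(S_a)\subset S_a$, and $\Phi_b=\Lambda$ on $S_a$ for every $b\geq a$.
\end{lemma}

\begin{proof}
    On $S_a$ we have $\rho/2-\sigma/4\leq3\sigma/4+a\leq2(\sigma/2)+2a$, which proves the inclusion.
    We also have $(\rho-2b)/5\leq2\sigma/5\leq\sigma/2$, so $\hat\sigma=\sigma/2$.
\end{proof}

\section{Nowhere Bulging}\label{sec:bulging}

We now prove Lemma~\ref{lemma:A}.
Throughout this section, $A$ is a saturated set that meets $\Omega$.
The aim is to show that $A$ accumulates on every point of the invariant line $\set{w=0}$ from every direction.
This is the form that nowhere bulging takes for our maps.
We begin by finding points of $A$ in the plane $\Pi$.

\begin{claim}\label{claim:q}
    The set $A$ contains $q$.
\end{claim}

\begin{proof}
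    Let $p_0\in A\cap\Omega$.
    By \ref{adm:a}, the point $\pi(p_0)$ has iterated preimages arbitrarily close to $t_*$.
    By \eqref{eq:repelling}, it therefore has a backward orbit $(t_j)$ that converges to $t_*$.
    Apply Lemma~\ref{lemma:shadowing} with $\xi_0=(0,0)$, which is fixed by every $\Phi_b$.
    The resulting points $p_j\in A$ stay in a compact subset of $\Omega$.
    Any accumulation point lies in $A$ and has the form $(z_0,e^{\eta_0}v_*)$ with $z_0,\eta_0\in\CC$.

    Using square roots with nonnegative real part, define
    \begin{equation*}
        z_j\coloneqq1+\sqrt{1+z_{j-1}},\qquad\eta_j\coloneqq\tfrac12(\eta_{j-1}-\Log z_j)
    \end{equation*}
    for $j\geq1$.
    Here $\re z_j\geq1$.
    By \eqref{eq:plane}, the points $(z_j,e^{\eta_j}v_*)$ form a backward orbit, so they lie in $A$.
    Since
    \begin{equation*}
        \abs{z_j-3}=\frac{\abs{z_{j-1}-3}}{\abs{2+\sqrt{1+z_{j-1}}}}\leq\frac{\abs{z_{j-1}-3}}2,
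    \end{equation*}
    we have $z_j\to3$, and then $\eta_j\to-\log3$.
    Thus this backward orbit converges to $q$.
\end{proof}

\begin{claim}\label{claim:large-w}
    For every $\rho\geq0$ there is a point $p\in A\cap\Pi\cap\Omega$ with $L(p)=(0,\rho)+O(1)$.
\end{claim}

\begin{proof}
    We pull $q$ back with the other branch of $f^{-1}$.
    Set $z_0\coloneqq3$ and $z_j\coloneqq1-\sqrt{1+z_{j-1}}$.
    Then $z_1=-1$, $z_2=1$, $z_3=1-\sqrt2\in[-\frac12,\frac12]$, and
    \begin{equation*}
        z_j=-\frac{z_{j-1}}{1+\sqrt{1+z_{j-1}}}.
    \end{equation*}
    Hence the numbers $z_j$ are real and nonzero, and they tend to $0$ geometrically.
    The ratios $\abs{z_j/z_{j-1}}$ thus tend to $\frac12$ geometrically, and so $\log\abs{z_j}=-j\log2+O(1)$.

    Let $y_0\coloneqq\frac13$, and choose $y_j$ with $z_jy_j^2=y_{j-1}$.
    By \eqref{eq:plane} and Claim~\ref{claim:q}, the points $(z_j,y_jv_*)$ lie in $A$.
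    The numbers $c_j\coloneqq\log\abs{y_j}-j\log2$ satisfy $c_j=c_{j-1}/2+O(1)$, so they are bounded.
    Therefore $L(z_j,y_jv_*)=(0,j\log2)+O(1)$, and we take $j=\lfloor\rho/\log2\rfloor$.
\end{proof}

Let $\widetilde A\subset\CC\times\PP^k$ be the set of all $(z,t)$ for which there are points $(z_i,w_i)\in A\cap\Omega$ with
\begin{equation*}
    z_i\to z,\qquad w_i\to0,\qquad[w_i]\to t.
\end{equation*}
This set is closed.
The next claim uses the cancellation for the first time.

\begin{claim}\label{claim:levels}
    For every $\sigma>0$ there is a point $(z,t)\in\widetilde A$ with $\log^+\abs{z}=\sigma+O(1)$.
\end{claim}

\begin{proof}
    By \ref{adm:c}, we can fix a backward orbit $(t_j)$ of $t_0=t_*$ with $b\coloneqq\beta(t_1)<\infty$.
    Let $N\geq1$ and $s\coloneqq2^N\sigma$.
    Claim~\ref{claim:large-w} gives a point $p_0\in A\cap\Pi\cap\Omega$ with $L(p_0)=(0,5s+2b)+O(1)$.
    Since
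    \begin{equation*}
        \Phi_b(0,5s+2b)=(s,2s+b),
    \end{equation*}
    Lemma~\ref{lemma:shadowing} provides a preimage $p_1\in A$ with $\pi(p_1)=t_1$ and $L(p_1)=(s,2s)+O(1)$.

    Apply Lemma~\ref{lemma:shadowing} again, now starting from $p_1$ and from the point $(s,2s)\in S_0$.
    By Lemma~\ref{lemma:linear} and \eqref{eq:Lambda}, after $N$ steps we reach a point $p^{(N)}\in A\cap\Omega$ with
    \begin{equation*}
        L(p^{(N)})=\Lambda^N(s,2s)+O(1)=\Bigl(\sigma,\ \Bigl(2-\frac N2\Bigr)\sigma\Bigr)+O(1).
    \end{equation*}
    The error is bounded independently of $N$ and $\sigma$.
    As $N\to\infty$, the $w$-coordinate of $p^{(N)}$ tends to $0$ and the $z$-coordinate stays bounded.
    Since $\PP^k$ is compact, a subsequence yields the required point of $\widetilde A$.
\end{proof}

\begin{claim}\label{claim:nowhere}
    We have $\widetilde A=\CC\times\PP^k$.
\end{claim}

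\begin{proof}
    We first show that
    \begin{equation}\label{eq:tilde}
        z\neq0\ \text{ and }\ (f(z),h(t))\in\widetilde A\quad\Longrightarrow\quad(z,t)\in\widetilde A.
    \end{equation}
    Let $(z_i',w_i')\in A\cap\Omega$ satisfy $z_i'\to f(z)$, $w_i'\to0$, and $[w_i']\to h(t)$.
    As $h$ is open, there are vectors $v_i$ with $H(v_i)=w_i'$ and $[v_i]\to t$.
    They tend to $0$.
    The polynomials in \eqref{eq:quintic} formed with $z_i'$ and $v_i$ therefore converge to $\zeta\,(f(\zeta^2)-f(z))$, and so they have zeros $\zeta_i$ that converge to a square root of $z\neq0$.
    By Lemma~\ref{lemma:preimages}, the points $(\zeta_i^2,v_i/\zeta_i)$ lie in $A\cap\Omega$ for large $i$.
    This proves \eqref{eq:tilde}.

    Now fix $\abs{u}>1$ and $t\in\PP^k$.
    For large $N$, Claim~\ref{claim:levels} and \eqref{eq:chebyshev} give points $(\chi(u_N),t_N)\in\widetilde A$ with $\abs{u_N}>1$ and
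    \begin{equation*}
        \log\abs{u_N}=2^N\log\abs{u}+O(1).
    \end{equation*}
    Hence we can choose roots $\hat u_N$ of $u_N$ of order $2^N$ such that $\hat u_N\to u$.
    By \ref{adm:a}, we can also choose $\hat t_N\in h^{-N}(t_N)$ such that $\hat t_N\to t$.
    Applying \eqref{eq:tilde} $N$ times and using \eqref{eq:chebyshev}, we get $(\chi(\hat u_N),\hat t_N)\in\widetilde A$.
    In the limit, $(\chi(u),t)\in\widetilde A$.
    Since the image of $\chi$ is dense in $\CC$, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:A}]
    Let $w\in\CC^{k+1}$ satisfy $\ell(w)\neq0$.
    By Claim~\ref{claim:nowhere}, there are points $(z_i',w_i')\in A\cap\Omega$ that converge to $(\ell(w),0)$ with $[w_i']\to h([w])$.
    By Lemma~\ref{lemma:lifting}, they have preimages that converge to $(0,w)$.
    These preimages lie in $A$ by \eqref{eq:omega}, so $(0,w)\in A$.
    As $\ell\not\equiv0$, such points are dense in $\set{z=0}$.
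\end{proof}

\section{Preimages of the Hyperplane}\label{sec:hyperplane}

It remains to prove Lemma~\ref{lemma:B}.
Throughout this section, $A$ is a saturated set that contains $\set{z=0}$.
We use the cancellation a second time, now in a direction close to $t_*$ where the perturbation has a prescribed strength.

\begin{claim}\label{claim:directions}
    For every sufficiently large real number $b$ there is a backward orbit $(t_j)_{j\geq0}$ under $h$ with $\beta(t_1)=b$ and $\beta(t_j)\geq b/2$ for all $j\geq1$.
    These orbits can be chosen so that $t_j\to t_*$ as $b\to\infty$, uniformly in $j\geq1$.
\end{claim}

\begin{proof}
    Let $V$ be a linear complement of the line $t_*$ in $\CC^{k+1}$.
    We use the chart $\tau\mapsto[v_*+\tau]$, $\tau\in V$, with a norm as in \eqref{eq:repelling}.
    Since $\ell(v_*)=0$, for small $\tau$ we have
    \begin{equation}\label{eq:beta}
        \beta([v_*+\tau])=-\log\abs{\ell(\tau)}+O(1).
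    \end{equation}
    Fix $\tau_*\in V$ with $\ell(\tau_*)\neq0$.
    The function $s\mapsto\beta([v_*+s\tau_*])$ is continuous and equals $-\log s+O(1)$ for small $s>0$.
    For large $b$, it therefore takes the value $b$ at some $s$ with $-\log s=b+O(1)$.

    Let $t_1\coloneqq[v_*+s\tau_*]$ and $t_0\coloneqq h(t_1)$, and obtain $t_2,t_3,\dots$ by applying the local inverse of $h$.
    By \eqref{eq:repelling}, the coordinate of every $t_j$, $j\geq1$, has norm at most $s\norm{\tau_*}$.
    This gives the uniform convergence.
    By \eqref{eq:beta}, it also gives $\beta(t_j)\geq b-O(1)\geq b/2$ for large $b$.
\end{proof}

\begin{claim}\label{claim:all-sizes}
    For every $\sigma>0$ and $\rho\in\RR$ there is a point $p\in A\cap\Pi\cap\Omega$ with $\norm{L(p)-(\sigma,\rho)}_\infty\leq C$.
\end{claim}

\begin{proof}
    For $N\geq1$, put $(\sigma_N,\rho_N)\coloneqq\Lambda^{-N}(\sigma,\rho)$ and
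    \begin{equation*}
        b_N\coloneqq\rho_N-2\sigma_N=2^N\Bigl(\rho+\Bigl(\frac N2-2\Bigr)\sigma\Bigr).
    \end{equation*}
    Then $b_N\to\infty$.
    For large $N$, let $(t_j)$ be the backward orbit given by Claim~\ref{claim:directions} for $b=b_N$.
    Choose $w_0$ on the line $t_0$ with $\log\norm{w_0}=2\rho_N+\sigma_N$.
    By assumption, $p_0\coloneqq(0,w_0)$ lies in $A$.

    Apply Lemma~\ref{lemma:shadowing} with $\xi_0=L(p_0)=(0,2\rho_N+\sigma_N)$.
    Since $2\rho_N+\sigma_N-2b_N=5\sigma_N$, we have
    \begin{equation*}
        \xi_1=\Phi_{b_N}(\xi_0)=(\sigma_N,\rho_N)\in S_{b_N/2}.
    \end{equation*}
    As $\beta(t_j)\geq b_N/2$, Lemma~\ref{lemma:linear} shows that $\xi_{N+1}=\Lambda^N(\xi_1)=(\sigma,\rho)$.
    We obtain a point $p^{(N)}\in A\cap\Omega$ with $\norm{L(p^{(N)})-(\sigma,\rho)}_\infty\leq C$ and $\pi(p^{(N)})=t_{N+1}$.
    These points stay in a compact subset of $\Omega$, and $\pi(p^{(N)})\to t_*$ as $N\to\infty$.
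    Any accumulation point has the required properties.
\end{proof}

To pass from sizes to positions, we use B\"ottcher coordinates on $\Pi$.

\begin{claim}\label{claim:plane}
    The set $A$ contains $\Pi$.
\end{claim}

\begin{proof}
    For $\abs{u}>1$, let $\varphi(u)\coloneqq\Log(1-u^{-3})-\Log(1-u^{-1})$, so that $\chi(u)=ue^{\varphi(u)}$.
    The series in
    \begin{equation*}
        B(u)\coloneqq\exp\Bigl(\sum_{j=0}^\infty2^{-j-1}\varphi\bigl(u^{2^j}\bigr)\Bigr)
    \end{equation*}
    converges locally uniformly.
    We have $B(u)^2=e^{\varphi(u)}B(u^2)$, and $B(u)\to1$ as $u\to\infty$.
    On $D\coloneqq\set{(a,c)\in\CC^2\mid\re a>0}$, define
    \begin{equation*}
        \Psi(a,c)\coloneqq\Bigl(\chi(e^a),\ \frac{e^c}{B(e^a)}\,v_*\Bigr).
    \end{equation*}
    This map is continuous and $2\pi i$-periodic in both variables.
    Its image consists of the points $(z,yv_*)$ with $z\notin[-1,3]$ and $y\neq0$, and is thus dense in $\Pi$.
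    Extend $\Lambda$ to a complex linear map of $\CC^2$, which maps $D$ onto itself.
    From \eqref{eq:plane} and $\chi(u)/B(u)^2=u/B(u^2)$, we get
    \begin{equation}\label{eq:conjugacy}
        F(\Psi(a,c))=\Psi(2a,2c+a)=\Psi(\Lambda^{-1}(a,c)).
    \end{equation}
    Moreover, $L(\Psi(a,c))=(\re a,\re c)+O(1)$ for $\re a\geq1$.

    Fix $\eta\in D$, and apply Claim~\ref{claim:all-sizes} to the real part of $\Lambda^{-N}(\eta)$.
    For large $N$, the resulting point of $A$ has a large $z$-coordinate, so it equals $\Psi(\eta_N)$ for some $\eta_N\in D$ with $\re\eta_N=\re\Lambda^{-N}(\eta)+O(1)$.
    By periodicity, we can adjust the imaginary parts so that
    \begin{equation*}
        \eta_N=\Lambda^{-N}(\eta)+O(1).
    \end{equation*}
    Since $A$ is saturated, \eqref{eq:conjugacy} implies that $\Psi(\Lambda^N(\eta_N))\in A$.
    By \eqref{eq:Lambda}, the norm of $\Lambda^N$ tends to $0$, and hence $\Lambda^N(\eta_N)\to\eta$.
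    Thus $\Psi(\eta)\in A$ for every $\eta\in D$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:B}]
    For $t\in\PP^k$, let $\Pi_t$ be the plane of all $(z,w)$ with $w$ on the line $t$.
    Then $F(\Pi_t)\subset\Pi_{h(t)}$.
    If $A$ contains $\Pi_{h(t)}$, then it contains $\Pi_t\cap\set{z\neq0}$, and hence its closure $\Pi_t$.
    By Claim~\ref{claim:plane}, $A$ therefore contains $\Pi_t$ for every iterated preimage $t$ of $t_*$.
    These preimages are dense in $\PP^k$ by \ref{adm:a}, so $A=\CC^n$.
\end{proof}

The proof of Theorem~\ref{thm:main} is now complete.

\section{The Equilibrium Measure}\label{sec:measure}

In this last section, we regard $F$ as a rational self-map of $\PP^n$.

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
    We first compute the topological degree.
    A generic $w'\in\CC^{k+1}$ has $2^{k+1}$ preimages $v$ under $H$, none of which lies in $\set{\ell=0}$.
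    For each of them, the rational function $\zeta\mapsto\zeta^4-2\zeta^2+\ell(v)/\zeta$ has degree five.
    Hence \eqref{eq:quintic} has five distinct nonzero solutions for generic $z'$.
    Two distinct pairs $(v,\zeta)$ give the same point in Lemma~\ref{lemma:preimages} exactly when they are negatives of each other.
    Together with \eqref{eq:omega}, this shows that $d_n(F)=5\cdot2^k$.

    Apply Theorem~\ref{thm:DN} to $F$, $h$, and $\pi$, where $n-k=2$ and $d_j(h)=2^j$.
    The cases $p=0$, $p=1$, and $p=n$ give
    \begin{equation*}
        \delta_0=1,\qquad\delta_1\leq d_1(F)\leq3,\qquad\delta_2=5.
    \end{equation*}
    For $p<n$, it follows that $d_p(F)\leq\max\set{3\cdot2^k,\,5\cdot2^{k-1}}<d_n(F)$.
    So the topological degree is dominant, and Theorem~\ref{thm:DNT} applies.

    The equilibrium measure $\mu$ has no mass on the hyperplane at infinity or on the line $\set{w=0}$.
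    It is thus a probability measure on $\CC^n$, and $A\coloneqq\CC^n\cap\supp\mu$ meets $\Omega$.
    We show that $A$ is saturated.
    Let $p\in\set{z\neq0}$ satisfy $F(p)\in A$, and let $\phi\geq0$ be a continuous function with compact support in $\CC^n$ and $\phi(p)>0$.
    Outside a proper analytic set, $F_*\phi(x)$ is the sum of the values of $\phi$ at the preimages of $x$.
    Since $F$ is open near $p$, this function is positive $\mu$-almost everywhere in a neighborhood of $F(p)$.
    Therefore
    \begin{equation*}
        d_n(F)\int\phi\,d\mu=\int F_*\phi\,d\mu>0,
    \end{equation*}
    and $p\in A$.
    By Lemmata~\ref{lemma:A} and~\ref{lemma:B}, we conclude that $A=\CC^n$.

    Every nonempty open subset of $\CC^n$ thus has positive measure.
    By the last assertion of Theorem~\ref{thm:DNT}, it contains a repelling periodic point.
    Finally, $\mu$ is mixing and hence ergodic.
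    Birkhoff's Ergodic Theorem, applied to a countable basis of open sets, shows that $\mu$-almost every orbit visits every nonempty open set with positive lower frequency.
\end{proof}

\begin{thebibliography}{DNT15}

\bibitem[AL19]{AL}
L.~Arosio and F.~L\'arusson, \emph{Chaotic holomorphic automorphisms of Stein manifolds with the volume density property}, J. Geom. Anal. \textbf{29} (2019), 1744--1762.

\bibitem[Ber98]{Bernardes}
N.~C. Bernardes, Jr., \emph{On orbits of polynomial maps in Banach spaces}, Quaestiones Math. \textbf{21} (1998), 311--318.

\bibitem[BJ00]{BJ}
E.~Bedford and M.~Jonsson, \emph{Dynamics of regular polynomial endomorphisms of $\CC^k$}, Amer. J. Math. \textbf{122} (2000), 153--212.

\bibitem[BP13]{BP}
N.~C. Bernardes, Jr. and A.~Peris, \emph{On the existence of polynomials with chaotic behaviour}, J. Funct. Spaces Appl. (2013), Art. ID 320961.

\bibitem[CM18]{CM}
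R.~Cardeccia and S.~Muro, \emph{Orbits of homogeneous polynomials on Banach spaces}, 2018, arXiv:1806.11543.

\bibitem[DN11]{DN}
T.-C. Dinh and V.-A. Nguy\^en, \emph{Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. \textbf{86} (2011), 817--840.

\bibitem[DNT15]{DNT}
T.-C. Dinh, V.-A. Nguy\^en, and T.~T. Truong, \emph{Equidistribution for meromorphic maps with dominant topological degree}, Indiana Univ. Math. J. \textbf{64} (2015), 1805--1828.

\bibitem[DS06]{DS}
T.-C. Dinh and N.~Sibony, \emph{Distribution des valeurs de transformations m\'eromorphes et applications}, Comment. Math. Helv. \textbf{81} (2006), 221--258.

\bibitem[FJ11]{FJ}
C.~Favre and M.~Jonsson, \emph{Dynamical compactifications of $\CC^2$}, Ann. of Math. (2) \textbf{173} (2011), 211--248.

\bibitem[FM89]{FM}
S.~Friedland and J.~Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems \textbf{9} (1989), 67--99.

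\bibitem[FS97]{FS}
J.~E. Forn{\ae}ss and N.~Sibony, \emph{The closing lemma for holomorphic maps}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 821--837.

\bibitem[Gue05]{Guedj}
V.~Guedj, \emph{Ergodic properties of rational mappings with large topological degree}, Ann. of Math. (2) \textbf{161} (2005), 1589--1607.

\bibitem[Mil06]{Milnor}
J.~Milnor, \emph{Dynamics in one complex variable}, third ed., Annals of Mathematics Studies, vol. 160, Princeton University Press, 2006.

\bibitem[Mis81]{Misiurewicz}
M.~Misiurewicz, \emph{On iterates of $e^z$}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 103--106.

\bibitem[MP09]{MP}
F.~Mart\'inez-Gim\'enez and A.~Peris, \emph{Existence of hypercyclic polynomials on complex Fr\'echet spaces}, Topology Appl. \textbf{156} (2009), 3007--3010.

\bibitem[Pot26]{Potthink}
T.~Potthink, \emph{Fatou components of attracting skew products: from polynomial classification to transcendental complexity}, 2026, arXiv:2610.16583.

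\bibitem[PR26]{PR}
T.~Potthink and J.~Raissy, \emph{Non-bulging Fatou components for transcendental skew-products}, 2026, arXiv:2603.26202.

\bibitem[Rud80]{Rudin}
W.~Rudin, \emph{Function theory in the unit ball of $\CC^n$}, Springer, 1980.

\bibitem[Ued93]{Ueda}
T.~Ueda, \emph{Complex dynamical systems on projective spaces}, Chaotic dynamical systems (Kyoto, 1992), World Scientific, 1993, pp.~120--138.

\end{thebibliography}

\end{document}
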